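# The Haagerup property for small cancellation groups: the B(6) condition and the optimal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arzhantseva and Osajda proved that finitely generated groups with infinite C′(1/6) presentations have the Haagerup property. We prove this for all finitely generated B(6) and B(4)–T(4) presentations. In particular, pieces of length exactly one sixth of a relator are allowed. We then show that 1/6 is the exact threshold: for every λ > 1/6 and every p, there is an infinite hyperbolic group with property (T) that has both a finite C′(λ) presentation and a finite C(p) presentation. Under T(4), the exact threshold is 1/4.

## 1. Introduction

All small cancellation conditions in our theorems are classical, not graphical [LS77]. A presentation or 2-complex satisfies **B(2k)** if every subpath of a relator $r$ that is a concatenation of at most $k$ pieces has length at most $|r|/2$. Thus C′(1/6) implies B(6), and C′(1/4) implies B(4). The B-conditions allow flat planes, and pieces that occupy almost half of a relator.

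### Previous results

Wise [Wis04] constructed walls in B(6) and B(4)–T(4) complexes and used them to cubulate finitely presented groups. For infinite groups with finitely many generators and arbitrarily many relators, he showed that these conditions exclude property (T).

Arzhantseva and Osajda [AO15] proved the Haagerup property for all finitely generated C′(1/6) groups. They showed that in a simply connected C′(λ) complex with $\lambda\le 1/6$, the wall pseudometric and the path metric satisfy
$$d_{\rm wall}\ \ge\ \frac{1-6\lambda+4\lambda^2}{2-4\lambda}\,d .$$
They also showed that in general B(6) complexes $d_{\rm wall}$ can stay bounded while $d\to\infty$. They left open whether a group acting properly on a B(6) complex acts properly on its space with walls [AO15, §6].

There are versions for graphical presentations [AO14, Osa20] and for free products [MS17], under metric hypotheses. For classical infinite presentations, [AO15] is the best result I know of.

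On the negative side, graphical small cancellation groups can have property (T) [Gro03, OW07]. For λ > 1/5, every finitely presented group has a C′(λ) presentation [Gol78]. Munro and Petyt [MP24] found a C(6) group that is not cocompactly cubulated. Their group is virtually special, so it has the Haagerup property. They record as open whether there is a $p$ for which all C(p) groups are cocompactly cubulated.

### New results

**Theorem A.** *Let $G$ have a presentation with finitely many generators and arbitrarily many relators that satisfies B(6) or B(4)–T(4). Then $G$ acts properly on a space with walls.*

Consequently $G$ has the Haagerup property [CMV04], acts metrically properly on a CAT(0) cube complex [CN05], and satisfies the strong Baum–Connes conjecture [HK01].

Theorem A follows from a statement about Wise's walls. For complexes we use the conventions of §2; in particular, single edges count as pieces.

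**Theorem B.** *Let $X$ be a simply connected B(6) or B(4)–T(4) complex.*

1. *Suppose that $X^{(1)}$ is locally finite and that $\operatorname{Aut}(X)$ has finitely many orbits of vertices. Then for every $K$ there is $L_0$ such that $d(x,y)\ge L_0$ implies $d_{\rm wall}(x,y)>K$.*
2. *Suppose that $\lambda<1/4$ and that every piece in every cell $r$ has length at most $\lambda|r|$. Then $d_{\rm wall}\ge(1-4\lambda)\,d$.*

Part (1) answers the question of Arzhantseva and Osajda positively for actions that are cocompact on a locally finite 1-skeleton. Without any finiteness assumption the answer is negative (Remark 4.1). At λ = 1/6, part (2) improves their constant from 1/12 to 1/3.

**Theorem C.** *Let $p\ge7$.*

1. *For every $\lambda>1/6$ there is an infinite torsion-free hyperbolic group with property (T) that has a finite C(p) presentation and a finite C′(λ) presentation.*
2. *For every $\lambda>1/4$ there is such a group with a finite C(p) presentation and a finite C′(λ)–T(4) presentation.*

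These groups do not have the Haagerup property, and all their actions on CAT(0) cube complexes have bounded orbits [NR98]. So the question recorded in [MP24] has a negative answer. Theorems A and C together determine the thresholds.

**Corollary D.** *Consider the presentations on finitely many generators in which every piece of every relator $r$ has length at most $\lambda|r|$. They all define groups with the Haagerup property if and only if $\lambda\le1/6$. Those satisfying T(4) all do so if and only if $\lambda\le 1/4$.*

Sections 2–4 prove Theorems A and B. Sections 5 and 6 prove Theorem C and are independent of them.

## 2. Conventions and quoted facts

In §§2–4, $X$ is a simply connected combinatorial 2-complex. Its 2-cells, called *cells*, are attached along immersed cycles, and no two have the same boundary cycle.

A *piece* is a nontrivial subpath of a cell boundary that either occurs in cell boundaries in two essentially different ways, or is a single edge. Theorem A uses the usual definition of pieces; its proof deals with the difference. Condition T(4) says that no vertex link contains a cycle of length 3.

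We assume that either

- $k=3$ and $X$ satisfies B(6), or
- $k=2$ and $X$ satisfies B(4)–T(4).

Then $X$ satisfies C(2k). Indeed, a cell boundary made of fewer than $2k$ pieces would be covered by two overlapping paths, each of at most half its length. After subdividing all edges in two if necessary, all cells have even length. Subdivision preserves the hypotheses.

A *wall* is a class of the equivalence relation on edges generated by "being opposite in a cell". We use the following published facts.

**(F1)** [Wis04, §2] Cell boundaries are embedded. We identify a cell with its boundary cycle. A nontrivial path lying in two distinct cells is therefore a piece.

**(F2)** [Wis04, §3] Hypergraphs are embedded trees, and they separate. Explicitly, let Λ be a wall.

- Each cell contains either no edge of Λ or exactly one opposite pair of them.
- The graph $T_\Lambda$ with vertex set Λ, and one edge for each cell containing such a pair, is a tree.
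- Removing the open edges of Λ from $X^{(1)}$ leaves two components, and each edge of Λ joins one to the other.

We write $d_{\rm wall}(x,y)$ for the number of walls separating the vertices $x$ and $y$. Geodesics are taken in $X^{(1)}$.

Every closed path bounds a *reduced* disc diagram $D\to X$, that is, one in which cells sharing an edge have distinct images. A *spur* of $D$ is an edge ending in a vertex of valence one, its tip. A *shell* is a cell with boundary $QP$, where the outer path $Q$ is a subpath of the boundary cycle of $D$, and the inner path $P$ consists of at most $k$ interior arcs. Interior arcs map to pieces.

**(F3)** [MW02, Theorem 9.4] A reduced diagram is a vertex, a single cell, or a ladder, or else it has at least three spurs or shells in total. Each of the two ends of a ladder is a spur, or a shell whose inner path is trivial or a single arc.

## 3. How a wall returns to a geodesic

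**Lemma 3.1.** *Let $D$ be a reduced diagram with boundary path $\gamma\sigma^{-1}$, where γ is a geodesic and σ is immersed in $X$. Suppose that, for each cell $R$ in the image of $D$, every subpath of σ lying in $R$ is a concatenation of at most $k-1$ pieces. Then $\gamma=\sigma$.*

*Proof.* We induct on the number of edges of $D$. No spur has its tip in the interior of γ or σ, since both are immersed. By C(2k), no shell has its outer path in σ.

If σ is trivial, so is γ. If γ is trivial, then $D$ is not a single cell, by C(2k). It also has at most one spur or shell, namely at the base point. By (F3), $D$ is a vertex.

So assume that both paths are nontrivial. Call the two points of the boundary cycle where they meet the *ends*. If $D$ has a spur, its tip is an end; delete the spur and apply induction.

Suppose that $D$ has no spur. We find a cell $R$ with boundary $QP$, where $Q$ is a subpath of γ and $P$ is a concatenation of at most $k$ pieces.

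- If $D$ is a single cell, take $Q=\gamma$.
- If some shell has its outer path in γ, take that shell.
- Otherwise every shell has an end in the interior of its outer path. By (F3), $D$ is a ladder with exactly two shells, and each outer path has exactly one end in its interior. Take either shell. Let $P$ be its inner path together with the part of its outer path in σ.

By B(2k), $|P|\le|R|/2\le|Q|$. Since γ is geodesic, $|P|=|Q|=|R|/2$. Remove the open cell $R$ and the open path $Q$. This gives a smaller reduced diagram, in which γ is replaced by a geodesic running along $P$. By induction this geodesic is σ. Hence $P$ is a concatenation of at most $k-1$ pieces. Adding one edge of $Q$ to $P$ contradicts B(2k). ∎

Orient geodesics from left to right.

**Lemma 3.2.** *Let $e$ and $e'$ be successive crossings of a wall Λ by a geodesic γ. Let $e=e_0,r_1,e_1,\dots,r_m,e_m=e'$ be the geodesic between them in $T_\Lambda$.*

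*Then $m\ge2$, and the subpath of γ from $e$ to $e'$, inclusive, is a concatenation $\gamma_1\cdots\gamma_m$ of nontrivial paths. There are pieces $\rho_1,\dots,\rho_{m-1}$ such that, with $\rho_0$ and $\rho_m$ trivial,*
$$\rho_{i-1}^{-1}\gamma_i\rho_i\ \text{ is an arc of } r_i \text{ of length } |r_i|/2+1, \text{ with first edge } e_{i-1} \text{ and last edge } e_i. \tag{1}$$

*Proof.* Let $\gamma^\circ$ be the part of γ strictly between $e$ and $e'$, and let $H$ be the side of Λ containing it. Let $\alpha_i$ be the arc of $r_i$ in $H$, running from $e_{i-1}$ to $e_i$.

For $1\le i<m$, take the longest terminal segment of $\alpha_i$ whose reverse is an initial segment of $\alpha_{i+1}$. Let $\rho_i$ be this segment followed by $e_i$. It lies in $r_i$ and $r_{i+1}$, so it is a piece.

The arc formed by $e_{i-1},\alpha_i,e_i$ has length $|r_i|/2+1$. It begins with $\rho_{i-1}^{-1}$ and ends with $\rho_i$, and these cannot cover it, by B(2k). So (1) defines a nontrivial path $\gamma_i$. Write $\gamma_1\cdots\gamma_m=e\sigma e'$. The path σ lies in $H$ and has the same endpoints as $\gamma^\circ$. It is immersed, by the maximality in the definition of the $\rho_i$.

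Take a reduced diagram $D$ for $\gamma^\circ\sigma^{-1}$. None of its boundary edges maps to Λ. If an interior edge did, we could pass to opposite edges in $D$ indefinitely. That would give an infinite non-backtracking path in a finite part of the tree $T_\Lambda$. So no cell $R$ in the image of $D$ is one of the $r_i$.

Let τ be a subpath of σ lying in such a cell $R$. Its part in each $\gamma_i$ is trivial or a piece.

- If $k=3$, then by (1) no $\gamma_i$ is a piece. So τ has edges in at most two of the $\gamma_i$.
- If $k=2$, then τ cannot pass from $\gamma_i$ to $\gamma_{i+1}$. Otherwise the last edge of $\gamma_i$, the first edge of $\gamma_{i+1}$ and the first edge of $\rho_i$ would span a triangle in a link, with corners in $R$, $r_{i+1}$ and $r_i$.

Lemma 3.1 now gives $\gamma^\circ=\sigma$. Finally $m\ne1$, because an arc of $r_1$ of length $|r_1|/2+1$ is not geodesic. ∎

Call an edge of γ *right-returning* if its wall contains a later edge of γ, and *left-returning* if its wall contains an earlier one. Call it *good* if it is neither. As in [AO15], we count good edges: their walls are distinct and separate the endpoints of γ.

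For a right-returning edge $e$, apply Lemma 3.2 to $e$ and the next crossing of its wall, and put
$$r(e)=r_1,\qquad J(e)=\gamma_1,\qquad \rho(e)=\rho_1 .$$
Let $I(e)$ be the maximal subpath of γ that contains $e$ and lies in $r(e)$. After $\gamma_1$, the cell $r_1$ continues along $\rho_1$, while γ continues along $\gamma_2$. These have different first edges, by (1) for $i=2$. Hence $J(e)$ is the terminal segment of $I(e)$ beginning with $e$.

For left-returning edges define $r^-,J^-,\rho^-,I^-$ symmetrically. The mirror image of the next lemma holds for them.

**Lemma 3.3.** *Let $e$ be right-returning.*

(a) *We have $|J(e)|+|\rho(e)|=|r(e)|/2+1$. In particular, $J(e)$ is not a concatenation of at most $k-1$ pieces.*

(b) *Every right-returning edge $f$ of $I(e)$ satisfies $r(f)=r(e)$, and hence $I(f)=I(e)$.*

*Proof.* Part (a) follows from (1) and B(2k).

For (b), suppose that $s=r(f)$ differs from $r_1$. The part of $J(f)$ in $I(e)$ is then a piece. By (a) applied to $f$, the path $J(f)$ continues from $\gamma_1$ into $\gamma_2$.

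If $k=2$, the cells $s,r_1,r_2$ give a triangle in a link, as before. Let $k=3$. The two edges of $r_2$ at the initial vertex of $\gamma_2$ are the first edges of $\gamma_2$ and $\rho_1$. So $r_2$ does not contain the last edge of $\gamma_1$, and $s\neq r_2$. Since $\gamma_2$ is not a piece, $J(f)$ ends inside $\gamma_2$. Thus $J(f)$ is a concatenation of two pieces, contrary to (a). ∎

A geodesic lying in a cell contains no two opposite edges of that cell. By (F2), the edges of $I(e)$ therefore lie in distinct walls.

**Lemma 3.4.** *Any two vertices are joined by a geodesic for which every $J(e)$ contains a good edge.*

*Proof.* For a geodesic γ, let $\Phi(\gamma)$ be the sum, over all walls Λ, of the distances in $T_\Lambda$ between successive crossings of Λ. Among geodesics with the given endpoints, choose γ minimizing Φ.

Suppose that $J(e)$ contains no good edge. Put $r=r(e)$ and $I=I(e)$. The last edge $g$ of $J(e)$ is not right-returning, since otherwise $J(g)$ would be a single edge by Lemma 3.3(b). So $g$ is left-returning.

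Both $J^-(g)$ and $J(e)$ end with $g$. If $r^-(g)\ne r$, the shorter of them would be a piece, contrary to Lemma 3.3(a). So $r^-(g)=r$ and $I^-(g)=I$. By Lemma 3.3(b) and its mirror image,
$$\text{for every edge } f \text{ of } I,\ \text{ each of } r(f),\,r^-(f) \text{ equals } r \text{ whenever it is defined.} \tag{2}$$

Let $f$ be the last right-returning edge of $J(e)$, and let $f'$ be the next edge. Then $f'$ lies in $J(e)$ and is left-returning. Since $|J(f)|+|J^-(f')|=|I|+2$, Lemma 3.3(a) gives
$$|\rho(f)|+|\rho^-(f')|=|r|-|I| .$$
These two pieces start at the two ends of $I$ and run along the complementary arc $I'$ of $r$. So $I'$ is a concatenation of two pieces, and $|I'|\le|r|/2$. Since $I$ is geodesic, $|I|=|I'|=|r|/2$.

Replace $I$ by $I'$. The result is again a geodesic. In the ordered list of crossings of each wall, the only change is that an edge of $I$ is replaced by the opposite edge of $r$. By (2), the new edge is one step closer in the tree to both the preceding and the following crossing, when these exist. Since $e$ is right-returning, Φ strictly decreases. This is a contradiction. ∎

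## 4. Proofs of Theorems A and B

**Proof of Theorem B(1).** A subpath of a cell that is not a piece lies in no other cell. There are finitely many orbits of paths of each length. Hence for each $M$ there is an integer $\varphi(M)\ge0$ such that
$$\text{if a cell } r \text{ has a nontrivial subpath of length at most } M \text{ that is not a piece, then } |r|\le\varphi(M). \tag{3}$$

Suppose that $d_{\rm wall}(x,y)\le K$. Join $x$ to $y$ by a geodesic γ as in Lemma 3.4, and number its edges $1,\dots,L$. At most $K$ of them are good. We use the following observation twice.

(∗) *Let $J$ be a subpath of γ whose edges lie in distinct walls, and suppose that at most $t$ edges precede $J$. Then at most $t+K$ edges of $J$ are not right-returning.*

Indeed, each left-returning edge of $J$ shares its wall with an edge preceding $J$, so there are at most $t$ of them.

Let $t\ge0$ and suppose that $L\ge2t+K+1$. One of the edges numbered $t+1,\dots,2t+K+1$ is right-returning. Otherwise these $t+K+1$ edges would lie in distinct walls and contradict (∗). Call this edge $e$.

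At most $2t+K$ edges precede $J(e)$. By (∗), at most $2t+2K$ edges of $J(e)$ are not right-returning. Let $f$ be the last right-returning edge of $J(e)$. By Lemma 3.3, $J(f)$ is a subpath of $r(e)$ of length at most $2t+2K+1$, and it is not a piece. So (3) gives $|r(e)|\le\varphi(2t+2K+1)$.

Since $J(e)$ contains a good edge, there is a good edge with number in $(t,F(t)]$, where
$$F(t)=2t+K+1+\varphi(2t+2K+1).$$
Put $t_0=0$ and $t_{j+1}=F(t_j)$. If $L\ge t_{K+1}$, we obtain $K+1$ good edges, which is impossible. So $L_0=t_{K+1}$ works. ∎

**Proof of Theorem B(2).** Let γ be a geodesic of length $L$. Take its first right-returning edge $e$, then the first right-returning edge after $J(e)$, and so on. This covers all right-returning edges by edge-disjoint paths $J(e)$.

Fix one of these paths and put $r=r(e)$. By Lemma 3.3, each right-returning edge $f$ of $J(e)$ has $|J(f)|\ge(\frac12-\lambda)|r|+1$. Since $|J(e)|\le |r|/2$, the number of such edges is at most
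$$|J(e)|-(\tfrac12-\lambda)|r|\ \le\ 2\lambda|J(e)| .$$
So γ has at most $2\lambda L$ right-returning edges. By symmetry it has at most $2\lambda L$ left-returning edges. At least $(1-4\lambda)L$ edges are therefore good. ∎

**Proof of Theorem A.** First suppose that every generator occurring in a relator is a piece in the usual sense. Form the Cayley complex, with one cell for each cycle labelled by a relator, and subdivide its edges. It satisfies the assumptions of §2 and of Theorem B(1). Hence $g\mapsto d_{\rm wall}(1,g)$ is a proper function on $G$.

In general we induct on the number of generators. Suppose that a generator $s$ occurs in a relator but is not a piece. Then exactly one word of the symmetrized set of relators begins with $s$. No nontrivial element of a free group is conjugate to its inverse, so this word is $(su)^j$, where $u$ does not involve $s^{\pm1}$.

Replacing the generator $s$ by $su$ gives $G\cong G'*\mathbb Z/j$. Here $G'$ is presented by deleting $s$ and this relator, and the smaller presentation satisfies the same small cancellation condition.

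It remains to recall that proper actions on spaces with walls pass to free products. Pull the walls back to the factors, and extend the walls of each coset of a factor using the projection onto that coset. Add the walls given by the edges of the Bass–Serre tree. The wall length of an element then bounds both its number of syllables and the wall length of each syllable. ∎

**Remark 4.1.** Some finiteness assumption is necessary. Example 1 in [AO15, §6] gives B(6) discs $\Theta_n$ with vertices $a_n,e_n$ such that $d(a_n,e_n)=2n+6$ and $d_{\rm wall}(a_n,e_n)=6$. In their disjoint union, identify all the $a_n$ and $e_n$ to one point. The fundamental group is free on loops $t_n$ running from $a_n$ to $e_n$.

The universal cover is a tree of copies of the $\Theta_n$, so it is a B(6) complex. The action on it is free and metrically proper. However, $d_{\rm wall}(x_0,t_nx_0)=6$ for all $n$, where $x_0$ is the base vertex.

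**Example 4.2.** Theorem A applies to infinitely presented groups that have no C′(1/6) presentation. For $i\in\mathbb N$, choose positive words $x_i,y_i,z_i$ in $a,b$ of a common length $n_i$. Let $x_i$ begin and end with $a$, and let $z_i$ begin and end with $b$. Require that any subword occurring in two places in this family be shorter than a tenth of each word containing it. In
$$G=\langle a,b\mid x_iy_iz_ix_i^{-1}y_i^{-1}z_i^{-1},\ i\in\mathbb N\rangle,$$
the longest pieces of each relator have exactly one sixth of its length.

The presentation is C(6) without proper powers, hence aspherical. The $i$-th relator is the commutator of $x_iy_i$ and $z_iy_i$. So $H_2(G;\mathbb Q)$ is infinite dimensional, and $G$ is not finitely presented. Each of the resulting maps $\mathbb Z^2\to G$ is nonzero on rational $H_2$, hence injective. A C′(1/6) group contains no $\mathbb Z^2$, since two commuting elements already commute in a hyperbolic group defined by finitely many of the relators.

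## 5. C(p) groups with property (T)

We impose relations $wv_w=1$, where the words $w$ are long and the words $v_w$ are short. The words $w$ are walks in an expander. In every unitary representation they behave like random words, yet their number is only linear in the number of generators. This leaves room to choose the $v_w$ with no repeated two-letter subword.

Replacing independent steps by expander walks is a standard idea in derandomization; see for example [RV05]. Deducing (T) by comparing the displacements of long and short words goes back to [Gro03, Sil03].

Fix integers $q\ge7$, $n>4q^2$ and $c\ge0$, and put $\eta=1/(4n)$. For a suitable fixed degree ν, the non-bipartite Ramanujan graphs of [LPS88] give ν-regular simple graphs Γ with the following properties:

- the number $N$ of vertices is even and arbitrarily large;
- Γ has no triangles;
- the neighbour-averaging operator has norm at most η on functions of mean zero.

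Identify the vertices of Γ with an alphabet $A=S\sqcup S^{-1}$. The *turn* of a two-letter word $xy$ is the unordered pair $\{x^{-1},y\}$. It determines the word up to inversion.

Let $W$ be the set of words of length $n$ all of whose turns are edges of Γ. These words are reduced, and $|W|=N\nu^{n-1}$. In a uniformly random word $a_1\cdots a_n\in W$, each letter is uniform in $A$. Given $a_1,\dots,a_{j-1}$, the letter $a_j$ is a uniform neighbour of $a_{j-1}^{-1}$.

For each $w\in W$ we shall choose positive words $v_w=u_{w,0},\,u_{w,1},\dots,u_{w,c}$ of length $q$. The words $u_{w,i}$ with $i\geq1$ are needed only in §6. The *block* of $w$ consists of the cyclic word $wv_w$ and the words $u_{w,1},\dots,u_{w,c}$. Its letters outside $w$ are called *new*.

**Lemma 5.1.** *If $N$ is large enough, the words can be chosen so that:*

(i) *each generator occurs at most $4q\nu^{n-1}$ times in all the words $v_w$ together;*

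(ii) *a generator used as a new letter of a block occurs only once in that block, counting both signs, and no other block contains it together with another generator of that block;*

(iii) *the graph Ω on $A$ formed by all turns of all blocks has no triangles.*

*Proof.* Start with blocks containing only the words $w$. In rounds $i=0,\dots,c$, write the words $u_{w,i}$ from left to right, one letter at a time. In each round use each generator at most $B=4q\nu^{n-1}$ times. A round has $qN\nu^{n-1}$ steps, so at least $N/4$ generators are below this quota at every step.

At each step, consider the graph on $S$ in which two generators are adjacent if they already occur in a common block. A generator lies in at most $2n\nu^{n-1}+(c+1)B$ blocks, and a block has at most $n+(c+1)q$ letters. So the degrees of this graph are bounded independently of $N$. For large $N$ we can therefore choose the next letter $z$ below its quota, and at distance at least 3 from every generator already in the current block.

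This gives (i). It also gives (ii), because $z$ was not in the block, and the step brings together only pairs of generators that previously shared no block.

For (iii), initially $\Omega=\Gamma$. A step adds at most two turns. It adds two only at the last letter of $v_w$, and then they are disjoint, by (ii). So a newly created triangle would consist of one added turn and two earlier ones. This would put $z$ within distance 2 of the current block, contrary to its choice. ∎

By (ii), the words $wv_w$ are cyclically reduced, and
$$\text{a turn involving a new letter occurs only once among all the blocks.} \tag{4}$$

**Proposition 5.2.** *The presentation $G=\langle S\mid wv_w,\ w\in W\rangle$ satisfies C(q). The group $G$ is infinite, torsion-free and hyperbolic, and it has property (T).*

*Proof.* By (4), a piece containing a new letter has length one. So no relator is a product of fewer than $q$ pieces. By (ii), no relator is a proper power.

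A finite C(7) presentation without proper powers is aspherical and defines a torsion-free hyperbolic group; see [LS77, Chapter V] and [Gru15]. The Euler characteristic of our presentation complex is $1-N/2+N\nu^{n-1}>1$. So $G$ is nontrivial, and hence infinite.

Let π be a unitary representation of $G$, and put
$$\Delta=1-\frac1N\sum_{a\in A}\pi(a).$$
This operator is positive, and its kernel is the space of invariant vectors. We show that its spectral projection for $(0,\eta^2]$ vanishes. Then $\Delta\ge\eta^2$ whenever π has no nonzero invariant vector, which proves (T).

Suppose that ξ is a unit vector in the range of this projection. Put $b(g)=\pi(g)\xi-\xi$, so that $b(gh)=b(g)+\pi(g)b(h)$ and $\|b(g^{-1})\|=\|b(g)\|$. Let
$$\mathcal E=\frac1N\sum_{a\in A}\|b(a)\|^2=2\langle\Delta\xi,\xi\rangle>0 .$$
The mean of $b$ over $A$ is $-\Delta\xi$, and $\|\Delta\xi\|^2\le\eta^2\langle\Delta\xi,\xi\rangle\le\eta^2\mathcal E$.

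Let $\beta(a)$ be the average of $b$ over the neighbours of $a^{-1}$ in Γ. The spectral bound for Γ also holds for functions with values in a Hilbert space. Splitting $b|_A$ into its mean and a function of mean zero, we get
$$\frac1N\sum_{a\in A}\|\beta(a)\|^2\le\|\Delta\xi\|^2+\eta^2\mathcal E\le(2\eta)^2\mathcal E. \tag{5}$$

Let $w=a_1\cdots a_n$ be uniform in $W$. Then $b(w)=\sum_j\zeta_j$, where $\zeta_j=\pi(a_1\cdots a_{j-1})b(a_j)$, and $\mathbb E\|\zeta_j\|^2=\mathcal E$. For $i<j$, condition on $a_1,\dots,a_{j-1}$, and apply Cauchy–Schwarz and (5):
$$|\mathbb E\langle\zeta_i,\zeta_j\rangle|=|\mathbb E\langle\zeta_i,\pi(a_1\cdots a_{j-1})\beta(a_{j-1})\rangle|\le2\eta\,\mathcal E .$$
Therefore
$$\mathbb E\|b(w)\|^2\ge n\mathcal E-2\eta n^2\mathcal E=n\mathcal E/2 .$$

On the other hand $w=v_w^{-1}$ in $G$. So $\|b(w)\|^2$ is at most $q$ times the sum of $\|b(s)\|^2$ over the $q$ letters $s$ of $v_w$. By (i),
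$$\mathbb E\|b(w)\|^2\le\frac{q\cdot4q\nu^{n-1}}{N\nu^{n-1}}\sum_{s\in S}\|b(s)\|^2=2q^2\mathcal E .$$
Together these inequalities give $n\le4q^2$, a contradiction. ∎

## 6. Metric presentations of the same groups

We now cut each relator of $G$ into almost regular hexagons or squares. Let $k=3$ for Theorem C(1) and $k=2$ for Theorem C(2). Fix $\lambda>1/(2k)$ and $p\ge7$.

We consider discs tiled by $2k$-gons whose sides are subdivided into edges. The vertices of the unsubdivided tiling are called *nodes*.

**Lemma 6.1.** *There is such a disc $D$ whose boundary is a concatenation of two paths $\mathbf w,\mathbf v$, of lengths $n,q$, such that:*

(a) *$q\ge p$ and $n>4q^2$;*

(b) *every side of every cell $R$ has length less than $\lambda|R|$;*

(c) *interior nodes have valence 3 if $k=3$, and valence 4 if $k=2$;*

(d) *each node in the interior of $\mathbf w$ lies in two cells if $k=3$, and in three cells if $k=2$.*

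*Proof.* Take the regular tiling of the plane by $2k$-gons. Let $B_0$ be one tile, and let $B_j$ be the union of the tiles meeting $B_{j-1}$. Removing the interior of $B_0$ from $B_j$ gives an annulus with at most $8j^2$ tiles. Its two boundary circles are at distance at least $j$ in the 1-skeleton.

Choose an embedded edge path across the annulus that meets its boundary only at the endpoints. Let $\tau_i$, $i\in\mathbb Z$, be its consecutive lifts to the universal cover of the annulus. Let $D$ be the disc between $\tau_0$ and $\tau_{2j}$. It has at most $16j^3$ tiles, and so at most $96j^3$ sides.

Let $\mathbf w$ be the part of $\partial D$ lying over $\partial B_0$, and let $\mathbf v$ be the rest of $\partial D$. Then (c) and (d) hold. The endpoint of $\tau_j$ on $\mathbf w$ is at distance at least $j$ from $\mathbf v$. Indeed, a path from it to $\mathbf v$ either crosses the annulus or meets $j$ further disjoint lifts $\tau_i$.

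Since $2k\lambda>1$, there is an integer $C\ge1$ such that $(x+3)^7<2k\lambda x^7$ for all $x\ge C$. For a side $s$, let $\delta(s)$ be its distance from $\mathbf v$ in the unsubdivided 1-skeleton. Subdivide $s$ into $(C+\delta(s))^7$ edges.

The values of δ on the sides of one tile differ by at most 3, so (b) holds. Moreover,
$$j\le q\le96C^7j^3\qquad\text{and}\qquad n\ge(C+j-1)^7\ge j^7 .$$
As $C$ does not depend on $j$, condition (a) holds for large $j$. ∎

**Proof of Theorem C.** Take $D,n,q$ from Lemma 6.1. Orient the interior edges of $D$. Choose interior edges $t_1,\dots,t_c$ that form a spanning tree of the graph $D^{(1)}/\partial D$.

Apply §5 with these values of $n,q,c$. By Proposition 5.2, the resulting group $G$ is infinite, torsion-free and hyperbolic, has property (T), and has a finite C(p) presentation. It remains to construct the metric presentation.

*The presentation.* For each $w\in W$ take a copy $D_w$ of $D$. Label $\mathbf w$ by $w$ and $\mathbf v$ by $v_w$. Regard every interior edge of every $D_w$ as a further generator, and call the set of these generators $Z$. Let $t_{w,i}\in Z$ be the copy of $t_i$ in $D_w$. Let $\mathcal P$ be the presentation with generators $S\cup Z$ and two kinds of relators:

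1. the boundary words of all cells of all the discs $D_w$;
2. the words $t_{w,i}^{-1}u_{w,i}$, for $w\in W$ and $1\le i\le c$.

All these words are cyclically reduced.

*$\mathcal P$ presents $G$.* Attach the discs $D_w$ along their boundary words to the rose with petals $S$. The resulting complex has fundamental group $G$, and the set $T=\{t_{w,i}\}$ is a spanning tree of its 1-skeleton.

In the free group on $S\cup Z$, replace each generator outside $T$ by the corresponding loop through this tree, based at the vertex of the rose. This is a change of basis fixing $S\cup T$. Up to conjugation, it turns the relators of the first kind into the relators of the standard presentation of the fundamental group. So these relators present $G*F(T)$, with $S$ generating the factor $G$. The relators of the second kind then eliminate the free generators $T$.

*$\mathcal P$ satisfies C′(λ).* The turn at a corner of a cell is the pair of labels of the two edges leaving its vertex. We use three observations.

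- The edges leaving a given vertex of $D_w$ have distinct labels, because $wv_w$ is cyclically reduced.
- A letter of $Z^{\pm1}$ labels an outgoing edge at exactly one vertex of exactly one disc.
- For $i\ge1$, each generator in $u_{w,i}$ occurs only once in all the relators associated with $w$, by Lemma 5.1(ii).

By these observations and (4), each turn of a relator of the second kind occurs only once in $\mathcal P$. So the pieces of such a relator have length at most $1<\lambda(q+1)$.

Now let $R$ be a cell of $D_w$, and consider its turn at a node $o$. We claim that this turn also occurs only once in $\mathcal P$.

If both of its edges lie in $\partial D_w$, then $o$ lies in just one cell. By (d), $o$ is not interior to $\mathbf w$. So the turn involves a new letter, and (4) applies.

Otherwise the turn contains a letter of $Z^{\pm1}$. By the observations, it does not occur in a relator of the second kind, and it determines $o$ and the two edges at $o$. These edges span only one corner, because the link of a node is a path or a cycle of length at least 3. This proves the claim.

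Consequently no piece of $R$ runs across a node. Every piece lies in one side, and has length less than $\lambda|R|$ by (b). This proves part (1), and the C′(λ) assertion of part (2).

*$\mathcal P$ satisfies T(4) if $k=2$.* We must show that the graph formed by all turns of $\mathcal P$ has no triangle. Its edges between letters of $A$ belong to Ω. By Lemma 5.1(iii), a triangle would therefore have a vertex $t\in Z^{\pm1}$. Let $o\in D_w$ be the initial vertex of the edge labelled $t$.

The neighbours of $t$ are the labels of the edges next to it at $o$, and possibly one letter $x$ coming from some $u_{w,i}$ with $i\ge1$. Among the relators associated with $w$, the letter $x$ lies only in the turn $\{t,x\}$. By Lemma 5.1(ii), no relator associated with another word joins $x$ to a label in $D_w$. So $x$ is adjacent to no other neighbour of $t$.

The triangle thus consists of the labels $y,t,y'$ of three consecutive edges at $o$. If $y$ or $y'$ lies in $Z^{\pm1}$, then the turn $\{y,y'\}$ also occurs at $o$. The link of $o$ is then a 3-cycle, contrary to (c).

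Otherwise $o$ is a boundary node lying in exactly two cells. By (d) it is not interior to $\mathbf w$. So $\{y,y'\}$ is a turn of $wv_w$ involving a new letter, and by (4) it occurs nowhere else in the blocks. At $o$ it is not a corner of a cell, because $t$ lies between the two edges. Hence it is not a turn of $\mathcal P$, a contradiction. ∎

**Proof of Corollary D.** If all pieces have length at most $|r|/6$, then B(6) holds. If all have length at most $|r|/4$, then B(4) holds. So Theorem A gives the positive statements. Theorem C gives the negative ones, because an infinite group with property (T) does not have the Haagerup property. ∎
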